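\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{clm}[pro]{Claim}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\title{The isotopy problem for Heegaard splittings is unsolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a closed, orientable, irreducible 3-manifold in which no algorithm can decide whether two Heegaard surfaces of minimal genus are isotopic. This follows from a realization theorem. Let $F$ be a surface of positive genus with one boundary component. Then every finitely generated subgroup of the mapping class group of $F$ is the stabilizer of the isotopy class of a minimal genus Heegaard surface, in some manifold containing $F \times S^1$. It follows that the irreducible Heegaard splittings of a 3-manifold cannot in general be listed without repetition, and that stable genus is not computable.
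\end{abstract}
\maketitle

\noindent
Keywords: Heegaard Splitting, Curve Complex, Decision Problem

\section{Introduction.}

The classification problem for Heegaard splittings asks for a list of the irreducible Heegaard surfaces of a given closed 3-manifold in which each isotopy class appears exactly once. Many partial answers come from Hempel's {\it distance} \cite{hempel}. Hartshorn \cite{hartshorn} bounded the distance of a splitting by the complexity of any essential surface, and Bachman and Schleimer \cite{bs} did the same for knots in bridge position. Scharlemann and Tomova \cite{st, tomova} replaced the essential surface by a second splitting. They concluded that a splitting of high distance has no competitors of low genus.

There are also answers which assume nothing about distance. Li \cite{li1, li2} showed that a closed, irreducible, atoroidal manifold has finitely many splittings of each genus, and that a list containing all of them can be constructed. To remove the repetitions from such a list one must decide when two Heegaard surfaces are isotopic. Johnson \cite{johnson2} treated this problem for manifolds with suitable ideal triangulations, and Baroni \cite{baroni} solved the analogous problem for genus two surfaces in $S^3$. For closed manifolds there is the following result of Colding, Gabai and Ketover.

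\medskip
\noindent {\bf Theorem} \cite{cgk}. {\it Let $M$ be a closed, non-Haken, hyperbolic 3-manifold. One can construct a finite list of surfaces such that each irreducible Heegaard surface of $M$ is isotopic to exactly one member of the list.}
\medskip

If $M$ contains essential tori then twisting along them can produce infinitely many splittings of a single genus. This was found by Sakuma; see \cite{bd}. One might still expect the twisting to be simple enough for an algorithm to account for it. We show that it is not.

Let $F$ be a compact, oriented surface of positive genus with one boundary component. Let $\Mod(F)$ be its mapping class group relative to $\partial F$. If $F \times S^1$ lies in $M$ and $\phi \in \Mod(F)$, then $\phi \times \mathrm{id}$ extends by the identity to a homeomorphism $\hat\phi$ of $M$.

\medskip
\noindent {\bf Theorem \ref{t:main}.} {\it Let $H$ be a finitely generated subgroup of $\Mod(F)$ and let $k \ge 0$. There is a closed, orientable, irreducible 3-manifold $M \supset F \times S^1$, and a Heegaard surface $\Sigma \subset M$ of minimal genus, with the following properties.
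\begin{enumerate}
\item If $\phi \in H$ then $\hat\phi(\Sigma)$ is isotopic to $\Sigma$.
\item If $\phi \notin H$ then $\hat\phi(\Sigma)$ is not isotopic to $\Sigma$, even after both have been stabilized $k$ times.
\end{enumerate}}
\medskip

The isotopy in (1) preserves the sides of the surface, and (2) also excludes isotopies which exchange them.

Here is the idea of the proof. We glue $F \times S^1$ to a knot exterior $N$. This is a union of two handlebodies along a surface $P$, which plays the role of a bridge surface. The surface $P$ has a very large number of boundary curves, each of which is a fiber of $F \times S^1$. A system of disjoint arcs in $F$ therefore gives a system of annuli which closes $P$ up. Two facts now work together.

\begin{enumerate}
\item If $P$ has high distance, then any sweepout of $M$ of nearly minimal genus determines such a system of arcs, up to an error of a few arcs.
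\item A Heegaard surface carries all of the homology of $M$. By choosing the homology classes of $\partial P$ in the two handlebodies, modulo many primes, we can use this to dictate which patterns of arcs occur.
\end{enumerate}

An isotopy of Heegaard surfaces thus traces a path in a finite graph of patterns. Each pattern fills $F$, so a loop in the graph determines a mapping class. We design the graph so that these mapping classes form the group $H$.

Several of the tools are not new. We measure the distance of $P$ in its arc complex, as in \cite{bs}. The gluing of high distance in Lemma \ref{l:gluing} comes from arguments of Masur \cite{masur}, Kobayashi \cite{kobayashi} and Hempel \cite{hempel}. Lemma \ref{l:bound} is a variant of the subsurface distance bound of Johnson, Minsky and Moriah \cite{jmm}. Its use along a path of sweepouts follows Johnson \cite{johnson1}. Boolean formulas were encoded in Heegaard splittings, by a different mechanism, by Bachman, Derby-Talbot and Sedgwick \cite{bds}.

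In the last section we combine Theorem \ref{t:main} with a theorem of Mihailova \cite{mihailova} to obtain the following.

\medskip
\noindent {\bf Corollary \ref{c:unsolvable}.} {\it There is a closed, orientable, irreducible 3-manifold $M$ for which no algorithm decides whether two minimal genus Heegaard surfaces of $M$ are isotopic.}

\medskip
\noindent {\bf Corollary \ref{c:list}.} {\it For this manifold, no algorithm lists the irreducible Heegaard surfaces so that each isotopy class appears exactly once.}
\medskip

Thus the classification problem has no algorithmic solution in general, and neither does the isotopy problem for embedded surfaces in 3-manifolds. By contrast, the homeomorphism problem for closed orientable 3-manifolds is solvable, as are the word, conjugacy and membership problems in their fundamental groups \cite{afw, kuperberg}.

The surfaces in Theorem \ref{t:main} all differ by homeomorphisms of $M$. So our results leave room for the following.

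\medskip
\noindent {\bf Conjecture.} {\it There is an algorithm which decides whether two Heegaard surfaces of a closed, orientable 3-manifold differ by a homeomorphism.}

\section{Basic Definitions.}

All manifolds and surfaces are orientable. A {\it Heegaard surface} of a closed 3-manifold $M$ is a surface which cuts $M$ into two handlebodies. To {\it stabilize} it is to add a small unknotted handle. The {\it stable genus} of two Heegaard surfaces is the least genus at which their stabilizations are isotopic. A {\it sweepout} is a smooth function $h \colon M \to [0,1]$ such that $h^{-1}(0)$ and $h^{-1}(1)$ are spines of the two handlebodies and $h$ has no other critical points.

To {\it surger} a surface along a disk, which meets it only in the disk's boundary, is to replace a neighborhood of that curve by two copies of the disk. The curve need not be essential. Let $\Lambda$ be a closed surface in an open set $X \subset M$. We say that $\Lambda$ {\it reduces} to $\Lambda'$ in $X$ if $\Lambda'$ is obtained by isotopies and surgeries in $X$, and by discarding spheres. We will use three elementary facts.

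\begin{itemize}
\item[(R1)] Reduction does not increase the sum of $-\chi$ over the components which are not spheres.
\item[(R2)] After removing finitely many small disks, $\Lambda'$ is isotopic in $X$ to a subsurface of $\Lambda$.
\item[(R3)] If $Q$ is a connected subsurface of a closed, connected surface $\Lambda$, then $\pi_1(\Lambda)$ is generated by $\pi_1(Q)$ and at most $2(\mathrm{genus}(\Lambda)-\mathrm{genus}(Q))$ further elements.
\end{itemize}

For (R3), a component of $\Lambda-Q$ with genus $p$ and $q$ boundary curves requires $2p+q-1$ generators. It contributes $p+q-1$ to the difference of the genera.

Let $P$ be a compact surface with boundary. Its {\it arc complex} $\Gamma(P)$ has a vertex for each isotopy class of essential arc or essential, non-peripheral loop. Two vertices span an edge if they have disjoint representatives. The distance between two sets of vertices is the length of a shortest path joining them. For the surfaces we use, a path between two loops can be replaced by a path of loops which is at most twice as long \cite{mm}.

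Suppose $P$ is an essential subsurface of a closed surface $R$. A curve on $R$ {\it cuts} $P$ if it cannot be isotoped off $P$. If some component of a multicurve $C$ cuts $P$, then the essential components of $C \cap P$, taken in minimal position, form a set $\pi(C) \subset \Gamma(P)$ of diameter at most one. The distance between the projections of two curves is bounded in terms of their intersection number alone.

\section{Chord Diagrams.}

From now on $F$ is as in the introduction, and $\gamma$ is its genus. Choose an even number of disjoint intervals in $\partial F$, called {\it slots}, and partition them into pairs, called {\it chords}. A {\it diagram} is a set of chords. A {\it realization} of a diagram $D$ is a set of disjoint, properly embedded arcs in $F$, with one arc joining the two slots of each chord of $D$. Realizations are considered up to isotopies which keep the endpoints in the slots.

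A set of arcs {\it fills} if it cuts $F$ into disks. If $\alpha$ realizes $D$, then a regular neighborhood of $\partial F \cup \alpha$ is determined by $D$, and $\alpha$ fills exactly when this neighborhood has genus $\gamma$. So if one realization of $D$ fills then all do. In that case $\Mod(F)$ acts simply transitively on the realizations, by the Alexander trick.

We call $D$ {\it rigid} if it has a realization which fills, and still fills after any one arc is deleted. In a realization of a rigid diagram each arc is determined by the others, since it lies in one of their complementary disks.

Given a family $\cZ$ of rigid diagrams, let $\cG$ be the graph whose vertices are the realizations of the members of $\cZ$. Two vertices span an edge if one is obtained from the other by deleting an arc.

\begin{lem}
\label{l:wiring}
Let $H$ be a finitely generated subgroup of $\Mod(F)$. One can choose the slots, the chords, the family $\cZ$ and a vertex $\alpha_0$ of $\cG$ so that $\phi(\alpha_0)$ lies in the component of $\alpha_0$ if and only if $\phi \in H$.
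\end{lem}

\begin{proof}
For the moment consider arcs up to isotopy fixing their endpoints. Any two filling sets of arcs are joined by a sequence of filling sets, each obtained from the last by adding or deleting one arc. To see this, delete arcs until each set cuts $F$ into a single disk. Two such sets are related by arc slides and by isotopies which move the endpoints (see for example \cite{hkm}). An arc slide is performed by adding the new arc and deleting the old one. To move one endpoint along an interval which contains no other endpoint, replace its arc by a parallel copy twice, first on one side and then on the other.

Let $\phi_1, \dots, \phi_q$ generate $H$. Fix a filling set $\beta$, and choose such a sequence, of length at least three, from $\beta$ to each $\phi_i(\beta)$. Replace every endpoint by two nearby points and every arc by two parallel arcs, which we add or delete one at a time. Every set in these sequences now fills after any one arc is deleted.

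For each pair of points which occurs as the boundary of an arc, make a chord from two tiny slots near those points. Choose all of the slots to be disjoint. Each set of arcs becomes a realization of a rigid diagram, and $\beta$ and $\phi_i(\beta)$ realize the same diagram. So we have a simplicial graph $Z$, which is a wedge of $q$ circles, with a rigid diagram $D_z$ at each vertex $z$. The diagrams at adjacent vertices differ by one chord.

There may be unwanted coincidences or adjacencies among the $D_z$. To remove them, add a new chord $c_z$ for each vertex $z$, whose two slots are adjacent in $\partial F$. A small boundary parallel arc for $c_z$ can be added to any realization, so adding $c_z$ to a rigid diagram leaves it rigid. Let $\cZ$ consist of the diagrams
\[
D_z \cup \{c_z\} \quad \text{and} \quad D_z \cup \{c_z, c_w\},
\]
where $z$ is any vertex and $w$ is any neighbor of $z$. Two of these differ by one chord exactly when they are consecutive in one of the sequences
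\[
D_z \cup \{c_z\}, \quad D_z \cup \{c_z,c_w\}, \quad D_w \cup \{c_z,c_w\}, \quad D_w \cup \{c_w\}.
\]
Hence $\Mod(F)$ acts freely on $\cG$, and the quotient is a subdivision of $Z$. Let $\alpha_0$ be the vertex of $\cG$ given by $\beta$ and the small arc of the wedge point. The $i$th circle of $Z$ lifts to a path from $\alpha_0$ to $\phi_i(\alpha_0)$. So the stabilizer of the component of $\alpha_0$ is generated by the $\phi_i$.
\end{proof}

\section{The Manifold.}
\label{s:manifold}

Fix $H$ and $k$, and the objects given by Lemma \ref{l:wiring}. Let $n$ be the number of slots, and put
\[
\sigma = n+2\gamma-1.
\]
The construction has two parameters, an even integer $L$ and a distance $d$, which are chosen in that order. We call a quantity {\it small} if it has a bound which is independent of $L$ and $d$. We take $L$ to be large compared with the finitely many such bounds which appear in Section \ref{s:main}. We specify $d$ after Lemma \ref{l:bound}.

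Put $K=nL$ and mark $2L$ points in each slot. Number the marked points $1, \dots, 2K$ around $\partial F$, beginning with the first point of some slot. The first $L$ points of a slot $u$ form the {\it block} $A_u$ and the last $L$ form the block $B_u$. The {\it depth} of a marked point is its position, from $1$ to $L$, counted from the nearer end of its slot.

The interval between the points $j$ and $j+1$ is the $j$th {\it gap}. It is {\it upper} if $j$ is odd and {\it lower} if $j$ is even. A gap between two points of a block $B_u$ is {\it free}. All other gaps are {\it bound}; there are $K+n$ of them. The $2n$ gaps which lie between two different blocks are {\it corner} gaps, and they are all lower. The depth of any other gap is the lesser depth of its endpoints. Thus the upper gaps are those of odd depth.

\begin{dfn}
A {\it type} is a pair of blocks $(A_u,B_v)$. Order the slots of each chord $c=(u,v)$, and put
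\[
\mathrm{on}(c)=(A_u,B_v), \qquad \mathrm{off}(c)=(A_u,B_u).
\]
The {\it types of a diagram} $D$ are $\mathrm{on}(c)$ for $c \in D$, and $\mathrm{off}(c)$ for $c \notin D$. A {\it clause} is a cyclically ordered list of types, of one of two kinds:
\begin{enumerate}
\item a single type $(A_u,B_v)$, where $u$ and $v$ belong to different chords, or
\item the types of a diagram $D \notin \cZ$, in some fixed cyclic order.
\end{enumerate}
\end{dfn}

The clauses record the patterns that we will forbid. Number them $1, \dots, m$, and note that $m$ is small. An upper gap of depth $2q-1$ has {\it color} $q$, reduced modulo $m$ to lie in $\{1, \dots, m\}$.

\begin{dfn}
Let $a$ be a bound upper gap and $b$ a free upper gap. We say that $a$ {\it depends on} $b$ if either
\begin{enumerate}
\item the color of $b$ is less than the color of $a$, or
\item both have color $j$, the gap $a$ lies in the $A$-block of some type of the $j$th clause, and $b$ lies in the $B$-block of the next type of that clause.
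\end{enumerate}
A {\it circuit} is a cyclic sequence of pairs $(a_1,b_1), \dots, (a_r,b_r)$ of distinct gaps, with $r \ge 1$, such that each $a_i$ depends on $b_{i+1}$.
\end{dfn}

To each family of pairwise disjoint circuits assign its own odd prime $\ell$. Let $\nu_0$ be twice the product of these primes. When $a$ depends on $b$, use the Chinese remainder theorem to choose a positive even integer $\nu(a,b)$ as follows. Modulo $\ell$, it is $1$ if $(a,b)=(a_i,b_{i+1})$ in some circuit of the family belonging to $\ell$, and it is $0$ otherwise. For all other pairs of gaps put $\nu(a,b)=0$.

We now build a handlebody $N_+$ from the upper gaps, and a handlebody $N_-$ from the lower gaps, by the same recipe. Each gap $j$ will correspond to an oriented curve $x_j$ in the boundary of its handlebody.

Take a solid torus $V_b$ for each free gap $b$, and one more solid torus $V_0$. On $\partial V_b$ draw $1+\sum_a \nu(a,b)$ parallel, coherently oriented longitudes. One of them is $x_b$. Assign $\nu(a,b)$ of the others to each bound gap $a$. On $\partial V_0$ draw such longitudes as well, and assign $\nu_0$ of them to each bound gap.

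For each bound gap $a$ take a ball with an oriented circle on its boundary. Join this circle to each longitude assigned to $a$ by a 1-handle, whose feet lie on the two curves. Let $x_a$ be the oriented connected sum of the circle and these longitudes along the 1-handles.

Finally, take one more ball, and join it by a 1-handle to each component of the complement of the curves $x_j$ in the boundary. Attach at least one further 1-handle to this ball, choosing the numbers so that $N_+$ and $N_-$ have the same genus. The result has three properties.

\begin{itemize}
\item[(N1)] For each bound gap $a$ we have $[x_a]=\sum_b \nu(a,b)[x_b]$ in homology modulo $\nu_0$. In particular $[x_a]=0$ modulo $2$.
\item[(N2)] For each free gap $b$ there is a meridian disk $E_b$ of $V_b$ which meets $x_b$ once, meets the curve $x_a$ of each bound gap $\nu(a,b)$ times, and misses the remaining curves.
\item[(N3)] In $\pi_1(N_\pm)$, each $x_j$ is non-trivial and is not a proper power. No two are conjugate, even up to inversion.
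\end{itemize}

For (N3), use a maximal tree of the spine made from handles which leave the last ball. Then each $x_b$ is a generator. Each $x_a$ is a cyclically reduced product of at least two words $w y w^{-1}$. Here $y$ is the core of a solid torus, and $w$ is a generator which appears in no other factor of any of the curves.

Remove an open annulus about each $x_j$ from $\partial N_\pm$, and label its left and right boundary curves $j$ and $j+1$. This leaves two connected surfaces of the same genus, each with $2K$ labeled boundary curves. Identify them, preserving labels, with the two ends of a product $P \times [-1,1]$, to form an oriented manifold
\[
N = N_- \cup (P \times [-1,1]) \cup N_+.
\]
Its boundary is a torus, on which the curves $x_j$ are parallel and coherently oriented. We identify $P$ with $P \times \{0\}$. Let
\[
M = N \cup (F \times S^1).
\]
We glue so that the $j$th curve of $\partial P$ is the fiber over the $j$th marked point, and $x_j$ is the fiber over a point $p_j$ in the $j$th gap.

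It remains to choose the identification of the two copies of $P$. Let $\cD_\pm \subset \Gamma(P)$ be the set of loops which bound disks in $N_\pm$. Both sets are non-empty. Attaching 2-handles to $N_\pm$ along the curves $x_j$ gives a manifold bounded by the surface $\bar P$ obtained by capping $\partial P$. Let $\cL_\pm \subset H_1(\bar P;\FF_2)$ be the Lagrangian subspace of classes which die in that manifold.

\begin{lem}
\label{l:gluing}
For any $d$ the identification can be chosen so that $\cL_+=\cL_-$ and the distance from $\cD_-$ to $\cD_+$ is greater than $d$.
\end{lem}

\begin{proof}
The mapping classes of $P$ which preserve each boundary curve act transitively on the Lagrangian subspaces. So we may begin with $\cL_+=\cL_-$.

Let $\Delta$ be a maximal set of disjoint, non-parallel loops in $\cD_+$. Let $U_+$ be the set of projective measured laminations on $P$ whose intersection numbers with the loops of $\Delta$ are positive, and have all ratios less than two. This set is open, and it is non-empty by Dehn--Thurston coordinates.

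We claim that $U_+$ misses $\cD_+$. Suppose $\beta \in \cD_+$ meets $\Delta$ essentially. An outermost arc on its disk gives an essential arc of $\beta-\Delta$ which returns to the same side of some $\delta \in \Delta$. Surgery of $\delta$ along this arc gives two loops $\delta', \delta'' \in \cD_+$. By maximality both are parallel to members of $\Delta$. The arc is then a returning arc in the pair of pants bounded by $\delta$, $\delta'$ and $\delta''$. So $i(\beta,\delta)>i(\beta,\delta')+i(\beta,\delta'')$, and $\beta \notin U_+$. Define $U_-$ in the same way.

Pairs of fixed points of pseudo-Anosov maps are dense among pairs of projective laminations. This is a standard consequence of north--south dynamics and the minimality of the action \cite{flp, mp}. Choose such a map $\psi$ with attracting point $\lambda \in U_-$ and repelling point in $U_+$. After passing to a power, $\psi$ preserves each boundary curve and acts trivially on $H_1(\bar P;\FF_2)$. Regluing by $\psi^j$ keeps $\cL_+=\cL_-$ and replaces $\cD_+$ by $\psi^j(\cD_+)$. These sets converge uniformly to $\lambda$.

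Suppose that their distance from $\cD_-$ stays bounded. Pass to a subsequence along which they are joined to $\cD_-$ by paths of loops of one fixed length, with each vertex converging projectively. Consecutive limits have intersection number zero. Since $\lambda$ is filling and uniquely ergodic, all of the limits equal $\lambda$. So $\lambda$ lies in the closure of $\cD_-$, contrary to $\lambda \in U_-$.
\end{proof}

We use such an identification from now on, with $d \ge 3$. Put
\[
g=\mathrm{genus}(P)+K+\sigma.
\]

\section{Lemmas.}

An {\it arc system} is a set $\cA$ of disjoint, properly embedded arcs in $F$, each joining an odd marked point to an even one. It determines a surface
\[
Q(\cA)=P \cup (\cA \times S^1)
\]
of genus $\mathrm{genus}(P)+|\cA|$. The parity condition says exactly that this surface is two-sided. A {\it region} of $\cA$ is a component of $F$ cut along $\cA$. A {\it strip} is a disk region bounded by two arcs and two gaps, one inside an $A$-block and one inside a $B$-block. The two gaps of a strip are both upper or both lower.

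Let $\alpha$ be a vertex of $\cG$. We define an arc system $\cA(\alpha)$ which uses all of the marked points. Replace each arc of $\alpha$ by $2L$ parallel copies. These join points of equal depth. In each slot which $\alpha$ does not use, join the two points of each depth by an arc parallel to the slot.

Suppose that the vertex $\alpha'$ is obtained from $\alpha$ by adding an arc for the chord $c$. For $0 \le r \le L$ let $\cA_r$ be the system which agrees with $\cA(\alpha')$ at the points of depth at most $r$, and with $\cA(\alpha)$ at the other points. So $\cA_0=\cA(\alpha)$ and $\cA_L=\cA(\alpha')$. We call all of these systems {\it standard}.

The regions of a standard system are disks. Each is one of the following:
\begin{itemize}
\item a strip whose two gaps have equal depth,
\item a {\it corner region}, all of whose gaps are corner gaps, or
\item when $0<r<L$, the {\it switch}. This contains the four gaps of depth $r$ in the slots of $c$, which are alternately bound and free.
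\end{itemize}
The gaps of a region are all upper or all lower. So $Q(\cA)$ cuts $M$ into two pieces $M_\pm(\cA)$. These are obtained from $N_\pm$ by attaching the solid tori which lie over the upper and lower regions, respectively.

\begin{lem}
\label{l:acyclic}
In a standard system there is no circuit $(a_1,b_1), \dots, (a_r,b_r)$ such that $a_i$ and $b_i$ lie in a common region for every $i$.
\end{lem}

\begin{proof}
Suppose there is one. The gaps $a_i$ and $b_i$ have the same color, and they belong to the same chord. The color of $b_{i+1}$ is at most that of $a_i$. So all of the gaps have one color $j$, and all of the dependencies come from the $j$th clause. This clause cannot be of the first kind, since its two blocks would belong to different chords.

So it consists of the types of some $D \notin \cZ$, one for each chord. Each pair $(a_i,b_i)$ then lies in the blocks of one of these types, and the circuit passes through all of them. Thus each type of $D$ occurs in some upper region. This forces $D$ to be the diagram of $\alpha$ or of $\alpha'$, a contradiction.
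\end{proof}

Let $\cA$ be standard. In each corner region with $j$ gaps choose $j-1$ disjoint arcs, with endpoints on $\cA$, which separate the gaps from one another. In the switch choose one of the two arcs which join opposite arcs of $\cA$. The chosen arcs cut the regions into disks, each of which contains exactly one bound gap. Lift them to disjoint horizontal arcs in $F \times S^1$, which we call {\it tunnels}. Let $\Sigma(\cA)$ be the result of tubing $Q(\cA)$ along the tunnels.

\begin{lem}
\label{l:heegaard}
The surface $\Sigma(\cA)$ is a Heegaard surface of genus $g$. Its isotopy class does not depend on the choice of tunnels.
\end{lem}

\begin{proof}
There are $K+n$ bound gaps and $K+1-2\gamma$ regions. So there are $\sigma$ tunnels, and the genus is $g$.

Drill the upper tunnels out of $M_+(\cA)$. The vertical annulus through each tunnel becomes a disk. Cutting along these disks gives a manifold homeomorphic to $N_+$, with the annuli about $x_a$ and $x_b$ identified for certain disjoint pairs $(a,b)$. By Lemma \ref{l:acyclic} these pairs contain no circuit.

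We show that any such set of identifications gives a handlebody, by induction on the number of pairs. As there is no circuit, there is a pair $(a,b)$ such that no bound gap in the set depends on $b$. Make all of the other identifications first, which gives a handlebody. By (N2) the disk $E_b$ survives in it, meets $x_b$ once, and misses $x_a$. A neighborhood of $E_b \cup x_b$ is then a solid torus with longitude $x_b$, joined to the rest of the handlebody by a 1-handle. The last identification absorbs this solid torus and leaves only the 1-handle. This completes the induction.

The upper side of $\Sigma(\cA)$ is obtained by regluing along the disks and attaching 1-handles along the lower tunnels. So it is a handlebody. The same argument applies to the lower side, where there are no dependencies at all.

We turn to the choices. An isotopy or slide of the tunnels on one side of $Q(\cA)$ can be made to miss the feet of the tunnels on the other side. It then induces an isotopy of $\Sigma(\cA)$. In a corner region, the chosen arcs together with the arcs of $\cA$ form a spine of that region. So any two choices there differ by slides.

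Now consider the switch, with bound gaps $a,a'$ and free gaps $b,b'$. Its two possible tunnels differ by moving one end across the gap $b$ and the other end across the gap $b'$. To realize this by an isotopy, it is enough to find two disjoint disks on that side of $Q(\cA)$, lying outside the solid torus over the switch. One should meet the annulus over $b$ in a spanning arc, the other should do the same for $b'$, and the rest of their boundaries should lie on $Q(\cA)$.

If the switch is lower, then $E_b$ and $E_{b'}$ will do. Suppose it is upper, so that all other upper regions are strips. Put $\mu(b)=\mu(b')=1$. For each upper strip, with bound gap $a''$ and free gap $b''$, put
\[
\mu(b'')=\sum_f \nu(a'',f)\,\mu(f),
\]
where $f$ runs over the free upper gaps. By Lemma \ref{l:acyclic} this recursion is well founded. By the same lemma the corresponding sums for $a$ and $a'$ vanish, since a non-zero term would give a chain of dependencies from $a$ or $a'$ to $b$ or $b'$.

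Take $\mu(f)$ parallel copies of each disk $E_f$. Their union meets the two annuli at the ends of each upper strip in equal numbers of spanning arcs. Join these arcs by disjoint horizontal rectangles over the strip. Each copy of a disk, other than $E_b$ and $E_{b'}$, is now attached along the annulus of its own gap to exactly one earlier disk. So the result consists of two trees of disks, rooted at $E_b$ and $E_{b'}$. These are the required disks.
\end{proof}

\begin{lem}
\label{l:isotopy}
If $\alpha$ and $\alpha'$ lie in the same component of $\cG$, then $\Sigma(\cA(\alpha))$ is isotopic to $\Sigma(\cA(\alpha'))$, preserving sides.
\end{lem}

\begin{proof}
It is enough to compare $\cA_r$ with $\cA_{r+1}$ along an edge of $\cG$. The second is obtained from the first by a band move, along an arc $\tau$ which joins the two arcs of depth $r+1$ in the slots of $c$. If $r=0$ then $\tau$ divides a corner region into two corner regions. If $r>0$ then it divides the switch into two strips. In either case $\tau$ may be used as one of the tunnels for $\cA_r$. Replacing it by the cocore $\tau^*$ of the band gives a set of tunnels for $\cA_{r+1}$.

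Widen the tube along $\tau$ in the direction of the fiber. Near $\tau \times S^1$ the surface then agrees with $\cA_{r+1} \times S^1$ over one arc of the circle, and with $\cA_r \times S^1$ over the complementary arc. There is a saddle at each of the two transitions. Continuing to widen the first arc shrinks the second, until it becomes a tube along $\tau^*$.
\end{proof}

We next describe some homology classes of $M$. For a prime $\ell$, let
\[
W_\ell \subset H_1(F,\{p_1, \dots, p_{2K}\};\FF_\ell)
\]
consist of the classes $w$ whose boundary $\sum \lambda_j p_j$ satisfies $\sum \lambda_j [x_j]=0$ in $H_1(N_- \sqcup N_+;\FF_\ell)$. Closing up $w \times S^1$ by 2-chains in $N_\pm$ gives a class $z(w) \in H_2(M;\FF_\ell)$, represented by a cycle which misses $P$. This defines a linear map $z$, since $H_2(N_\pm)=0$.

Suppose $\delta$ is any arc in $F$ joining two marked points. Close up a horizontal lift of $\delta$ by a path in $P$. The resulting loop has intersection number $\pm\, w \cdot \delta$ with $z(w)$. By duality in $F$, these numbers determine $w$. So $z$ is injective.

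Let $W \subset H_1(F,\{p_j\};\FF_2)$ be the subspace of classes whose boundary lies in the bound gaps. It has dimension $2\gamma+(K+n)-1=K+\sigma$. By (N1) it is contained in $W_2$.

\begin{lem}
\label{l:minimal}
The Heegaard genus of $M$ is $g$.
\end{lem}

\begin{proof}
Let $\zeta$ be a mod 2 cycle in $P$ which represents a class of $\cL_+=\cL_-$. In each of $N_\pm$ it is homologous to a sum of curves $x_j$. So there is a 2-chain in $N$ which meets $P$ in $\zeta$, and whose boundary is a sum of fibers. By (N1) the fiber bounds modulo 2 in the complement of $P$. We obtain a 2-cycle in $M$ which meets $P$ in $\zeta$.

This gives $\mathrm{genus}(P)$ classes whose intersection numbers with loops in $P$ are linearly independent. The classes in $z(W)$ miss $P$. Therefore $H_2(M;\FF_2)$ has dimension at least $g$, and no Heegaard surface has smaller genus.
\end{proof}

To make use of distance we need one more closed surface. Let $\cA_*$ consist of $K$ parallel non-separating arcs, joining $j$ to $2K+1-j$. Put $R=Q(\cA_*)$. Each region of $\cA_*$ contains two gaps, which are both upper or both lower. So $R$ cuts $M$ into two pieces $M_\pm \supset N_\pm$. These are irreducible, as they are built from irreducible pieces along incompressible annuli.

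\begin{lem}
\label{l:hole}
The boundary of any compressing disk for $R$ in $M_\pm$ cuts $P$, and its projection is within distance one of $\cD_\pm$. Also, $M$ is irreducible.
\end{lem}

\begin{proof}
Let $E$ be such a disk, say in $M_+$, with $\partial E$ in minimal position with respect to $\partial P$. Remove the loops in which $E$ meets the annuli over the upper gaps. If $E$ now misses these annuli then $\partial E \in \cD_+$, because the fibers are essential in $M_+$.

Otherwise let $E'$ be an outermost subdisk. No arc of $\cA_*$ is parallel into a gap, so $E'$ lies in $N_+$. Its boundary consists of an essential arc $\beta$ of $P$ and an arc in one of the annuli. If the second arc is inessential, slide it off the annulus. If it is essential, take the frontier of a neighborhood of the union of $E'$ and the annulus. In both cases we get a member of $\cD_+$ disjoint from $\beta$.

As $d \ge 3$, any two compressing disks on opposite sides of $R$ meet. Let $C$ be the union of the maximal compression bodies for $R$ on its two sides. Then $R$ is a strongly irreducible Heegaard surface of $C$. By \cite{cg}, $C$ is irreducible with incompressible boundary. The same holds for the closure of each component of $M-C$. So $M$ is irreducible.
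\end{proof}

Fix disks $E_\pm \subset N_\pm$ with $\partial E_\pm \in \cD_\pm$. From an open regular neighborhood of $R \cup E_- \cup E_+$ remove the two arcs dual to these disks. What remains is a product $R \times (-2,2)$. We parametrize it so that it extends the product $P \times [-1,1]$, and so that its levels collapse onto the two dual arcs along meridians. Let $u$ be the second coordinate.

A {\it copy} of $P$ is a surface $P' \times \{u\}$, where $P'$ is isotopic to $P$ in $R$. Two copies in the same level always meet.

A closed surface $\Lambda \subset M$ is {\it generic} if it contains neither dual arc, and if the restriction of $u$ to $\Lambda$ has at most three critical points on each level, each of the form $\pm x^2 \pm y^j$ with $2 \le j \le 4$. These conditions hold for all members of a two-parameter family in general position \cite{cerf}.

\begin{lem}
\label{l:bound}
There is a universal constant $c$ with the following property. If a generic, connected surface $\Lambda$ of genus $g' \ge 2$ meets every copy of $P$, then the distance from $\cD_-$ to $\cD_+$ is at most $cg'$.
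\end{lem}

\begin{proof}
For a regular value $u$ let $C_u=\Lambda \cap (R \times \{u\})$. Some component of $C_u$ cuts $P$, since otherwise $\Lambda$ would miss a copy of $P$.

The surface $\Lambda$ misses a neighborhood of some point of each dual arc. So for $u$ near $\pm 2$, the multicurve $C_u$ misses a curve isotopic to $\partial E_\pm$. Choose regular values $u_0<\dots<u_N$, with at most one critical value between consecutive ones, so that $u_0$ and $u_N$ have this property. Write $C_i$ for $C_{u_i}$.

Up to isotopy, $C_i$ and $C_{i+1}$ agree outside at most three disks. In each of these disks each multicurve has at most two arcs. So the distance from $\pi(C_i)$ to $\pi(C_{i+1})$ is bounded by a universal constant.

We may assume that no $\pi(C_i)$ is within distance one of both $\cD_-$ and $\cD_+$. Choose $p<q$ so that $\pi(C_p)$ is within distance one of $\cD_-$, so that $\pi(C_q)$ is within distance one of $\cD_+$, and so that neither condition holds for any $i$ with $p<i<q$.

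For such $i$, a curve of $C_i$ which is inessential on $\Lambda$ is also inessential on $R$. Otherwise, choose a counterexample which is innermost on $\Lambda$. Surgering its disk along inessential curves gives a compressing disk for $R \times \{u_i\}$, and Lemma \ref{l:hole} contradicts the choice of $p$ and $q$. So for $p<i<q$ we may choose a curve $\beta_i \subset C_i$ which cuts $P$, and it is essential on $\Lambda$. These curves are disjoint. Hence they lie in at most $3g'-3$ isotopy classes on $\Lambda$.

Suppose that $p+1<i<j<q-1$, and that $\beta_i$ and $\beta_j$ cobound an annulus in $\Lambda$. Cut this annulus along $C_{p+1} \cup C_{q-1}$. The piece containing $\beta_i$ is a planar surface in $R \times [u_{p+1},u_{q-1}]$. Exactly one of its other boundary curves is essential in the annulus. The rest are inessential on $\Lambda$, and so on $R$. It follows that $\beta_i$ is homotopic in $R$ either to $\beta_j$ or to a curve of $C_{p+1} \cup C_{q-1}$.

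The sets $\pi(C_i)$, for $p<i<q$, are therefore covered by $3g'$ balls of radius two. They form a sequence with universally bounded steps, which begins and ends a bounded distance from $\cD_-$ and $\cD_+$. The lemma follows.
\end{proof}

The genus $g$ does not depend on $d$. So we may now complete the construction of $M$ by taking $d=c(g+k)+3$.

\section{Proof of Main Theorem.}
\label{s:main}

\begin{thm}
\label{t:main}
Let $H$ be a finitely generated subgroup of $\Mod(F)$ and let $k \ge 0$. There is a closed, orientable, irreducible 3-manifold $M \supset F \times S^1$, and a Heegaard surface $\Sigma \subset M$ of minimal genus, with the following properties.
\begin{enumerate}
\item If $\phi \in H$ then $\hat\phi(\Sigma)$ is isotopic to $\Sigma$.
\item If $\phi \notin H$ then $\hat\phi(\Sigma)$ is not isotopic to $\Sigma$, even after both have been stabilized $k$ times.
\end{enumerate}
\end{thm}

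Let $M$ be the manifold constructed above and let $\Sigma=\Sigma(\cA(\alpha_0))$. By Lemmas \ref{l:minimal} and \ref{l:hole}, the surface $\Sigma$ has minimal genus and $M$ is irreducible. Since $\hat\phi(\Sigma)=\Sigma(\cA(\phi(\alpha_0)))$, part (1) follows from Lemmas \ref{l:wiring} and \ref{l:isotopy}.

To prove part (2) we will attach a component of $\cG$ to a sweepout of genus $g+k$, and show that it does not change during an isotopy. Put
\[
e=\sigma+k, \qquad \rho=8e, \qquad X=M-(P \times \{-1,1\}).
\]
The numbers $e$ and $\rho$ are small. A surface of genus $g+k$ has Euler characteristic $\chi(P)-2e$.

\begin{clm}
\label{c:slab}
Let $\Lambda$ be a Heegaard surface of genus $g+k$ which misses $P \times \{u_1, \dots, u_q\}$, where $u_1<\dots<u_q$. In the complement of this set, $\Lambda$ reduces to a surface which meets $P \times [u_1,u_q]$ either not at all or in a single level $P \times \{u\}$. In particular, at most one consecutive pair of the surfaces $P \times \{u_i\}$ is separated by $\Lambda$.
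\end{clm}

\begin{proof}
The surface $\Lambda$ meets the annuli $\partial P \times [u_i,u_{i+1}]$ in loops. Remove the inessential ones by surgery. Then compress as much as possible inside each $P \times [u_i,u_{i+1}]$, and discard the spheres there. By \cite{waldhausen}, each remaining piece is a level surface or an annulus parallel into the vertical boundary. Push the annuli out.

The boundary curves of the level surfaces are essential in the complement of $P \times [u_1,u_q]$. So if there were two level surfaces, then (R1) would give $2|\chi(P)| \le |\chi(P)|+2e$. This is false, as $|\chi(P)| \ge 2K-2$ and $e$ is small. The last statement holds because our moves preserve the mod 2 intersection number with a vertical arc in each $P \times [u_i,u_{i+1}]$.
\end{proof}

\begin{dfn}
A Heegaard surface $\Lambda$ of genus $g+k$ is {\it placed} if it lies in $X$ and separates $P \times \{-1\}$ from $P \times \{1\}$. A {\it state} of $\Lambda$ is an arc system $\cA$, with at least $K-3e$ arcs, such that $\Lambda$ reduces in $X$ to a surface containing $Q(\cA)$.
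\end{dfn}

\begin{clm}
\label{c:state}
Every placed surface has a state.
\end{clm}

\begin{proof}
By Claim \ref{c:slab}, $\Lambda$ reduces in $X$ to a surface $\Lambda'$ which meets $P \times [-1,1]$ in $P$. None of the pieces of $\Lambda'-P$ adjacent to $P$ is a disk. By (R1) their total Euler characteristic is at least $-2e$. A surface with $\chi<0$ has at most $3|\chi|$ boundary curves. So at least $K-3e$ of the pieces are annuli.

These annuli lie in $N_- \cup (F \times S^1) \cup N_+$. Isotope them there, fixing their boundaries, to meet the annuli about the curves $x_j$ minimally. All loops of intersection are then essential. Suppose that some subannulus lies in $N_\pm$. By (N3), both of its boundary curves lie in the annulus about a single $x_j$. Together with a piece of that annulus, it bounds a solid torus in $N_\pm$. As $x_j$ is not a proper power, this solid torus is a parallelism, contradicting minimality.

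So the annuli lie in $F \times S^1$. They are incompressible and are bounded by fibers, so they can be made vertical. The resulting arcs satisfy the parity condition because $\Lambda'$ is two-sided.
\end{proof}

Let $\cA$ be a state of $\Lambda$. The genus of $Q(\cA)$ is at least $g+k-4e$. So (R2) and (R3) give the following.
\begin{itemize}
\item[$(*)$] Up to conjugacy, the image of $\pi_1(\Lambda)$ in $\pi_1(X)$ is generated by the image of $\pi_1(Q(\cA))$ and at most $\rho$ further elements.
\end{itemize}

\begin{clm}
\label{c:close}
Any two states of a placed surface have all but a small number of their arcs in common, up to isotopy.
\end{clm}

\begin{proof}
Let $Y$ be obtained from $F$ by adding a vertex $o$, and an edge from $o$ to each marked point. The space $X$ deformation retracts to the union of $F \times S^1$, the surface $P$, and slightly shrunken copies of $N_\pm$ attached along the annuli about the $x_j$. Map $F \times S^1$ to $F$ by projection. Map a collar of each curve of $\partial P$ to the corresponding edge, and the rest of $P$ to $o$. The projection is null-homotopic on each attaching annulus, so it extends over $N_\pm$. This gives a map $X \to Y$.

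For a state $\cA$, the image of $\pi_1(Q(\cA))$ in $\pi_1(Y,o)$ is generated by at most $K$ loops. Each leaves $o$, follows one arc of $\cA$, and returns. Let $\cA'$ be a second state. Apply $(*)$ to both states, and add one element to account for the conjugation. We find a subgroup $J<\pi_1(Y,o)$, of rank at most $K+\rho+1$, which contains the loops of $\cA$ and of $\cA'$.

Consider the cover of $Y$ corresponding to $J$. Each of the $2K$ edges at its base point ends in a component of the preimage of $F$. Call two marked points equivalent if their edges end in the same component. For an equivalence class $T$, let $r_T$ be the rank of the fundamental group of that component. The union of these edges and components carries a free factor of $J$, of rank $\sum (|T|-1+r_T)$. Since $\sum |T|=2K$, we conclude that
\[
\sum_T \left(\tfrac12|T|-1+r_T\right) \le \rho+1.
\]

The two ends of an arc of $\cA$ or $\cA'$ are equivalent. So there are at most $6e$ classes with $|T|=1$, and each contributes at least $-1/2$. A class with $|T|=2$ and $r_T=0$ contributes zero. Any other class contributes at least $|T|/6$. So all but a small number of the marked points lie in classes with $|T|=2$ and $r_T=0$, and are used by both states. The arcs of $\cA$ and $\cA'$ at such a point have lifts with the same endpoints in a simply connected cover of $F$. They are therefore homotopic, and so isotopic.
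\end{proof}

We now determine what a state $\cA$ can look like. Since $\Lambda$ is a Heegaard surface, it carries all of $H_1(M;\FF_\ell)$. By $(*)$, the image of $H_1(Q(\cA);\FF_\ell)$ has codimension at most $\rho$. Suppose that $w \in W_\ell$ has intersection number zero with each arc of $\cA$. Then $z(w)$ annihilates this image. As $z$ is injective, we have the following for every prime $\ell$.
\begin{itemize}
\item[$(**)$] The classes in $W_\ell$ which have intersection number zero with every arc of $\cA$ form a subspace of dimension at most $\rho$.
\end{itemize}

An arc has {\it type} $(A_u,B_v)$ if it joins these two blocks. A {\it band} is a sequence of arcs of one type in which consecutive arcs cobound strips.

\begin{clm}
\label{c:bands}
All but a small number of the arcs of a state have a type. The arcs which have a type form a small number of bands.
\end{clm}

\begin{proof}
Each arc defines a linear function on $W$, which has dimension $K+\sigma$. If both ends of the arc lie in $B$-blocks, then this function depends only on the class of the arc relative to the $n$ intervals spanned by those blocks. That relative homology group has dimension $\sigma$. So by $(**)$ at least $K-\rho$ arcs have an end in an $A$-block. There are only $K$ points in the $A$-blocks. Hence at least $K-2\rho$ arcs have exactly one end in an $A$-block, and these have a type.

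Cut $F$ along only the arcs which have a type. For a resulting region $\Omega$, let $s(\Omega)$ be the number of its sides which lie on these arcs. Then
\[
\sum_\Omega \left(\chi(\Omega)-\tfrac12 s(\Omega)\right)=\chi(F).
\]
A disk with one side contributes $1/2$. It must contain a corner gap, so there are at most $2n$ such disks. A disk with two sides contributes zero. Any other region contributes at most $-s(\Omega)/6$. So all but a small number of the sides belong to disks with two sides. Such a disk is a strip unless it contains a corner gap or an unused marked point, and there are a small number of those. So all but a small number of the sides face strips, and the claim follows.
\end{proof}

Call a type {\it heavy} in a state if the state has at least $L/4n$ arcs of that type. By Claim \ref{c:bands}, and since $L$ is large, a heavy type has a band which contains at least $m(\rho+1)$ upper strips.

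\begin{clm}
\label{c:clause}
In a state, the types of a clause are never all heavy.
\end{clm}

\begin{proof}
We first show that there cannot be $\rho+1$ disjoint circuits in which every pair $(a_i,b_i)$ consists of the two gaps of a strip. Suppose there is such a family, and let $\ell$ be its prime. For each circuit let $w$ be the sum of the cores of its strips, oriented from $b_i$ to $a_i$. By (N1) and the choice of $\nu$, we have $[x_{a_i}]=[x_{b_{i+1}}]$ modulo $\ell$. So $\sum_i ([x_{a_i}]-[x_{b_i}])=0$, and $w \in W_\ell$. These $\rho+1$ classes are independent and miss the arcs of the state. This contradicts $(**)$.

Now take a band with $m(\rho+1)$ consecutive upper strips. Parallel arcs meet $\partial F$ in opposite orders at their two ends. Also, depth increases along $\partial F$ in an $A$-block and decreases in a $B$-block. So the colors of the two gaps of an upper strip in the band differ by a constant, modulo $m$.

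Suppose the constant is not zero. In $\rho+1$ of the strips the bound gap has color $m$, and the free gap has a smaller color. Each of these is a circuit of length one, contradicting the first paragraph. So the constant is zero. Thus for each $j$ the band contains $\rho+1$ strips in which both gaps have color $j$.

If all the types of the $j$th clause were heavy, we could choose $\rho+1$ such strips of each type. Taking one strip of each type, in the cyclic order of the clause, gives a circuit. So we would again have $\rho+1$ disjoint circuits.
\end{proof}

\begin{dfn}
Suppose that all of the types of a diagram $D$ are heavy in a state. By Claim \ref{c:clause} we have $D \in \cZ$. For each $c \in D$ choose an arc of type $\mathrm{on}(c)$ from the state. These arcs realize $D$, so they form a vertex of $\cG$. We say that the state {\it carries} this vertex.
\end{dfn}

\begin{clm}
\label{c:component}
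Every state carries a vertex. All of the vertices carried by the states of a placed surface $\Lambda$ lie in a single component $\kappa(\Lambda)$ of $\cG$.
\end{clm}

\begin{proof}
Fix a state and a chord $c=(u,v)$. All but a small number of the $L$ points of $A_u$ are ends of arcs which have a type. By Claim \ref{c:clause}, fewer than $L/4$ of these arcs run to other chords. So at least one of $\mathrm{on}(c)$ and $\mathrm{off}(c)$ has $L/3$ arcs or more. Choosing such a type for each chord gives a diagram, and hence a carried vertex.

By Claim \ref{c:close}, these types are heavy in any second state of $\Lambda$, and we may choose arcs which are common to the two states. So any two states of $\Lambda$ carry a common vertex.

It remains to compare two vertices carried by one state. For a given diagram $D$ the choice of arcs does not matter. Indeed, we may change the arcs one at a time, and $D$ is rigid. If the types of both $D$ and $D'$ are heavy, pass from $D$ to $D'$ by changing one chord of their symmetric difference at a time. The types of each intermediate diagram are heavy. The corresponding carried vertices form a path in $\cG$.
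\end{proof}

By definition, $\kappa(\Lambda)$ is unchanged by an isotopy of $\Lambda$ in $X$. We must now deal with isotopies which leave $X$.

Stabilize $\Sigma$ and $\hat\phi(\Sigma)$, each $k$ times, inside $F \times S^1$. Call the results $\Lambda_0$ and $\Lambda_1$. These surfaces are placed. Compressing their tubes and added handles shows that $\cA(\alpha_0)$ and $\cA(\phi(\alpha_0))$ are states of them. Hence
\[
\alpha_0 \in \kappa(\Lambda_0) \quad \text{and} \quad \phi(\alpha_0) \in \kappa(\Lambda_1).
\]

Suppose that $\Lambda_0$ is isotopic to $\Lambda_1$ in $M$. Applying the ambient isotopy to a sweepout gives a path of sweepouts $h_s$, for $s \in [0,1]$, with $h_0^{-1}(1/2)=\Lambda_0$ and $h_1^{-1}(1/2)=\Lambda_1$. Perturb the isotopy so that all of the surfaces $h_s^{-1}(t)$, for $0<t<1$, are generic. This moves $\Lambda_0$ and $\Lambda_1$ only by isotopies in $X$.

\begin{dfn}
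A {\it frame} for $h_s$ is a triple $(t,P_-,P_+)$, where $P_-$ and $P_+$ are copies of $P$, such that $h_s<t$ on $P_-$ and $h_s>t$ on $P_+$.
\end{dfn}

\begin{clm}
\label{c:frames}
Each $h_s$ has a frame.
\end{clm}

\begin{proof}
Let $t_+$ be the supremum, over all copies of $P$, of the minimum of $h_s$ on the copy. Let $t_-$ be the infimum of the maximum. Some level of $R \times (-2,2)$ meets the spines in finitely many points, so some copy misses the spines. Hence $t_+>0$ and $t_-<1$.

If $t_-<t_+$ then there is a frame. Otherwise $0<t_+ \le t_-<1$, and the surface $h_s^{-1}(t_+)$ meets every copy of $P$. By Lemma \ref{l:bound} this contradicts the choice of $d$.
\end{proof}

The two copies in a frame lie in different levels. So there is an isotopy of $R \times (-2,2)$, compactly supported and taking levels to levels, which carries $P_- \cup P_+$ to $P \times \{-1,1\}$. It carries $h_s^{-1}(t)$ to a placed surface. We define $\kappa(t,P_-,P_+)$ to be the component of $\cG$ attached to this surface.

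This does not depend on the straightening isotopy. Two choices differ by a map which takes levels to levels and preserves $P \times \{-1,1\}$. After a vertical isotopy, this map is given by a path $f_u$ in $\mathrm{Diff}_0(R)$ such that $f_{-1}$ and $f_1$ preserve $P$. An element of $\mathrm{Diff}_0(R)$ which preserves the essential subsurface $P$ is isotopic to the identity through maps which preserve $P$. Also, $\mathrm{Diff}_0(R)$ is simply connected \cite{ee}. So the two placed surfaces are isotopic in $X$.

\begin{clm}
\label{c:independent}
All frames for $h_s$ give the same component of $\cG$.
\end{clm}

\begin{proof}
First consider two frames $(t,P_-,P_+)$ and $(t,P_-,P_+')$. Moving a copy to a nearby level does not change $\kappa$, so we may assume that the three copies lie in different levels. Straighten all three to have the form $P \times \{u\}$, and apply Claim \ref{c:slab}.

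We find that $P_-$ is not the middle copy. We also obtain a reduced surface which meets the product spanned by the three copies in a single level, and which misses the product between $P_+$ and $P_+'$. We may slide $P_+$ to $P_+'$ in the complement of this surface. So the placed surfaces given by the two frames reduce in $X$ to isotopic surfaces, which meet $P \times [-1,1]$ in a single level. The proof of Claim \ref{c:state} now gives them a common state. Thus the two frames give the same component. The same argument applies if we change $P_-$ instead.

In general, let $(t,P_-,P_+)$ and $(t',P_-',P_+')$ be frames with $t \le t'$. Then
\[
\kappa(t,P_-,P_+)=\kappa(t,P_-,P_+')=\kappa(t',P_-,P_+')=\kappa(t',P_-',P_+').
\]
The middle equality holds because the levels of $h_s$ between $t$ and $t'$ miss $P_-$ and $P_+'$.
\end{proof}

We can now finish the proof of Theorem \ref{t:main}. By Claims \ref{c:frames} and \ref{c:independent}, each $s$ determines a component of $\cG$. A frame for $h_s$ is also a frame for all nearby sweepouts, and the corresponding placed surfaces are isotopic in $X$. So the component is locally constant in $s$, and therefore $\kappa(\Lambda_0)=\kappa(\Lambda_1)$. This means that $\alpha_0$ and $\phi(\alpha_0)$ lie in the same component of $\cG$. By Lemma \ref{l:wiring}, we have $\phi \in H$. \qed

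\section{Applications.}

For algorithmic statements we fix a triangulation of $M$, and we present a surface as a subcomplex of a subdivision.

\begin{cor}
\label{c:unsolvable}
There is a closed, orientable, irreducible 3-manifold $M$ for which no algorithm decides whether two minimal genus Heegaard surfaces of $M$ are isotopic.
\end{cor}

\begin{proof}
Let $F$ have genus two, and choose two disjoint one-holed tori in $F$. In each of them take the squares of the Dehn twists about two curves which meet once. Their action on homology shows that these four maps generate a direct product of two free groups of rank two. By Mihailova's theorem \cite{mihailova}, this product has a finitely generated subgroup $H$ for which no algorithm decides whether a given word in the four generators represents an element of $H$.

Apply Theorem \ref{t:main} to $H$. Fix PL representatives for $\Sigma$, and for the four homeomorphisms of $M$ given by the generators. From a word representing $\phi$ we can compute the surface $\hat\phi(\Sigma)$. It is isotopic to $\Sigma$ exactly when $\phi \in H$.
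\end{proof}

Note that the manifold, the genus, and one of the two surfaces are fixed in advance. The essential tori cannot be avoided. A closed, orientable, irreducible, atoroidal manifold has only finitely many splittings of each genus \cite{li1}, and so the search in the next proof solves the problem for any one such manifold and genus.

\begin{cor}
\label{c:list}
For this manifold, no algorithm lists the irreducible Heegaard surfaces so that each isotopy class appears exactly once.
\end{cor}

\begin{proof}
We allow the list to be infinite. If two surfaces are isotopic, then a search through subdivisions and elementary moves eventually confirms it. The surfaces $\hat\phi(\Sigma)$ are irreducible, since they have minimal genus and $M$ is irreducible. So given such a list, we could search until we had matched both $\Sigma$ and $\hat\phi(\Sigma)$ with entries. They are isotopic exactly when the two entries are the same. This would decide membership in $H$.
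\end{proof}

\begin{cor}
\label{c:stable}
For each $k$ there is a closed, orientable, irreducible 3-manifold in which no algorithm computes the stable genus of two minimal genus Heegaard surfaces, even to within an error of $k$.
\end{cor}

\begin{proof}
Apply Theorem \ref{t:main} to the same group $H$, with $2k$ in place of $k$. The stable genus of $\Sigma$ and $\hat\phi(\Sigma)$ equals the genus $g$ of $\Sigma$ when $\phi \in H$. Otherwise it is greater than $g+2k$. An estimate with error at most $k$ would distinguish these cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{afw} M. Aschenbrenner, S. Friedl and H. Wilton, {\it Decision problems for 3-manifolds and their fundamental groups}, Geom. Topol. Monogr. 19 (2015), 201--236.

\bibitem{bd} D. Bachman and R. Derby-Talbot, {\it Non-isotopic Heegaard splittings of Seifert fibered spaces}, Algebr. Geom. Topol. 6 (2006), 351--372.

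\bibitem{bds} D. Bachman, R. Derby-Talbot and E. Sedgwick, {\it Computing Heegaard genus is NP-hard}, in: A Journey Through Discrete Mathematics, Springer, 2017.

\bibitem{bs} D. Bachman and S. Schleimer, {\it Distance and bridge position}, Pacific J. Math. 219 (2005), 221--235.

\bibitem{baroni} F. Baroni, {\it Classification of genus-two surfaces in $S^3$}, arXiv:2309.05387.

\bibitem{cg} A. Casson and C. McA. Gordon, {\it Reducing Heegaard splittings}, Topology Appl. 27 (1987), 275--283.

\bibitem{cerf} J. Cerf, {\it La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{cgk} T. H. Colding, D. Gabai and D. Ketover, {\it On the classification of Heegaard splittings}, Duke Math. J. 167 (2018), 2833--2856.

\bibitem{ee} C. Earle and J. Eells, {\it A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969), 19--43.

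\bibitem{flp} A. Fathi, F. Laudenbach and V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{hartshorn} K. Hartshorn, {\it Heegaard splittings of Haken manifolds have bounded distance}, Pacific J. Math. 204 (2002), 61--75.

\bibitem{hempel} J. Hempel, {\it 3-manifolds as viewed from the curve complex}, Topology 40 (2001), 631--657.

\bibitem{hkm} K. Honda, W. Kazez and G. Mati\'c, {\it On the contact class in Heegaard Floer homology}, J. Differential Geom. 83 (2009), 289--311.

\bibitem{johnson1} J. Johnson, {\it Bounding the stable genera of Heegaard splittings from below}, J. Topol. 3 (2010), 668--690.

\bibitem{johnson2} J. Johnson, {\it Calculating isotopy classes of Heegaard splittings}, preprint, 2010.

\bibitem{jmm} J. Johnson, Y. Minsky and Y. Moriah, {\it Heegaard splittings with large subsurface distances}, Algebr. Geom. Topol. 10 (2010), 2251--2275.

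\bibitem{kobayashi} T. Kobayashi, {\it Heights of simple loops and pseudo-Anosov homeomorphisms}, Contemp. Math. 78 (1988), 327--338.

\bibitem{kuperberg} G. Kuperberg, {\it Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019), 189--241.

\bibitem{li1} T. Li, {\it Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. 167 (2007), 135--177.

\bibitem{li2} T. Li, {\it An algorithm to determine the Heegaard genus of a 3-manifold}, Geom. Topol. 15 (2011), 1029--1106.

\bibitem{masur} H. Masur, {\it Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems 6 (1986), 99--116.

\bibitem{mm} H. Masur and Y. Minsky, {\it Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

\bibitem{mp} J. McCarthy and A. Papadopoulos, {\it Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989), 133--166.

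\bibitem{mihailova} K. A. Mihailova, {\it The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.

\bibitem{st} M. Scharlemann and M. Tomova, {\it Alternate Heegaard genus bounds distance}, Geom. Topol. 10 (2006), 593--617.

\bibitem{tomova} M. Tomova, {\it Multiple bridge surfaces restrict knot distance}, Algebr. Geom. Topol. 7 (2007), 957--1006.

\bibitem{waldhausen} F. Waldhausen, {\it On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
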